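\documentclass[12pt,letterpaper]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ran}{r_{\mathrm{an}}}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\step}[1]{\par\medskip\noindent\framebox{\bf #1}\hspace{5pt}}
\DeclareMathOperator{\arccosh}{arccosh}

\newtheorem*{thm}{Main Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{quest}{Question}

\begin{document}

\title{Exponential moments of the analytic rank of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_D$ run through the quadratic twists of an elliptic curve $E/\Q$.  We show,
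with no unproved hypothesis, that $B^{\ran(E_D)}$ is bounded on average whenever
$1<B<7+4\sqrt3=13.928\ldots$, and that this remains true if the low-lying zeros of
$L(E_D,s)$ are counted together with the zero at $s=1$.  Consequently the $k$-th
moment of the analytic rank is at most $(k/7+O_E(1))^k$, and the proportion of twists
of analytic rank at least $R$ is $O_E(13.9^{-R})$, uniformly in $k$ and $R$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given an elliptic curve $E/\Q$ of conductor $N_E$ and an integer $D\ne0$, write
$E_D$ for the quadratic twist of $E$ by $D$.  By the modularity theorem \cite{bcdt},
$L(E_D,s)$ is entire and has a functional equation under $s\mapsto 2-s$.  We study
the distribution of the \textit{analytic rank}
$$
\ran(E_D):=\operatorname{ord}_{s=1}L(E_D,s).
$$
Goldfeld \cite{goldfeld} conjectured that its average is $1/2$.  Under the
generalized Riemann hypothesis (GRH) he bounded the average by $3.25$, and
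Heath-Brown \cite{hb04} lowered this to $1.5$.

Higher moments were taken up by Wong \cite{wong}; see also Miller and Wong
\cite{mw}.  Assume the GRH, and let $1+i\tau_D$ run through the non-trivial zeros of
$L(E_D,s)$.  Wong's theorem is that for $k=o(\log\log\log x)$, the smoothly weighted
$k$-th moment of
\begin{equation}\label{fejer}
\ran(E_D)+\sum_{\tau_D\ne0}
\Bigl(\frac{\sin(\tau_D(\log x)/2)}{\tau_D(\log x)/2}\Bigr)^2
\end{equation}
over $|D|\asymp x^{k/2}\log^{2k+2}x$ does not exceed
$\frac12(k+\frac12+\frac1{\sqrt3})^k+\frac12(k+\frac12-\frac1{\sqrt3})^k+o(1)$.
He deduces that for fixed $R$, a proportion $O(1.44467^{-R})$ of the twists have
analytic rank $\ge R$.

Unconditional results came more slowly.  Perelli and Pomyka\l a \cite{pp} showed that
the average over $|D|\le X$ is $o(\log X)$, and Li \cite{li} noted that his work on
the second moment of $L(E_D,1)$ leads to $O(\log\log X)$.  Goldfeld's conjecture is
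the subject of two recent preprints of OpenAI.  The first \cite[Theorem 1.2]{oa1}
combines Smith's theorem on Selmer coranks \cite{smith} with a $2$-converse theorem
(for rank zero see also \cite{bt}) to obtain
\begin{equation}\label{density}
\text{$\ran(E_D)=0$ and $\ran(E_D)=1$ each hold for half of the square-free $D$,}
\end{equation}
in the sense of natural density, both signs of $D$ being included.  The second
\cite{oa2} shows that a proportion $O(R^{-2})$ of the twists have analytic rank $>R$
when $R\le(\log X)^{3/5}$, and concludes that the average is $1/2$.  It does not treat
higher moments of the analytic rank.  Exponential decay without the GRH is known in
some other families, by Heath-Brown and Michel \cite{hbm} for newforms of prime level
and by \cite[Theorem 1.13]{six} for twists by all characters of prime modulus.  These
arguments use a second moment with a mollifier of length a power of the conductor,
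which is not available for quadratic twists.

We obtain exponential decay for quadratic twists, at an explicit rate, by another
route.  To include the low-lying zeros without assuming the GRH, put
$$
Z_D(x):=\sum_\rho\min\Bigl(1,\frac4{|\rho-1|^2\log^2x}\Bigr),
$$
where $\rho$ runs with multiplicity through the non-trivial zeros of $L(E_D,s)$, and
$\rho=1$ has weight $1$.  Then $Z_D(x)\ge\ran(E_D)$, and under the GRH $Z_D(x)$
majorizes (\ref{fejer}).

Throughout, implied constants may depend on $E$ and on parameters and smooth functions
that have been fixed.  We write $\sum^\flat$ for a sum over square-free integers, and
$\sum^*$ for a sum over positive odd square-free integers.

\begin{thm}
Let $E/\Q$ be an elliptic curve and let $1<B<7+4\sqrt3$.  There is a constant
$C=C(E,B)$ such that, for all $3\le x\le X$,
$$
\sum_{0<|D|\le X}B^{Z_D(x)}\le X\exp\Bigl(C\,\frac{\log X}{\log x}\Bigr).
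$$
In particular,
$$
\sum_{0<|D|\le X}B^{\ran(E_D)}\ll_{E,B}X.
$$
\end{thm}

The first consequence is a bound for all moments, with no relation imposed between
$k$ and $X$.

\begin{cor}\label{cor:moment}
There is a constant $C_E$ such that, for all $k\ge1$ and all $3\le x\le X$,
$$
\frac1{2X}\sum_{0<|D|\le X}Z_D(x)^k\le
\Bigl(\frac k7+C_E\frac{\log X}{\log x}\Bigr)^k.
$$
\end{cor}

Taking $x=X$, we bound the $k$-th moment of the analytic rank by $(k/7+C_E)^k$.
Compared with \cite{wong}, this removes the GRH and the restriction on $k$, and saves a
factor $\gg_E7^k$.  If instead $x$ is tied to $k$ and $X$ as in \cite{wong}, we get
$(O_E(k))^k$ for the full sum over zeros, without Wong's explicit constant.  Next we
have a uniform bound for the number of twists with many zeros at or near $s=1$.

\begin{cor}\label{cor:rank}
Fix $A\ge2$.  For all $R\ge0$ and $X\ge3$, the number of $0<|D|\le X$ for which
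$L(E_D,s)$ has at least $R$ non-trivial zeros in $|s-1|\le A/\log X$ is
$\ll_{E,A}13.9^{-R}X$.  In particular, $\ran(E_D)\ge\epsilon\log X$ for only
$O_E(X^{1-2.63\epsilon})$ of these $D$.
\end{cor}

Together with (\ref{density}), the Main Theorem yields exact limits.  This is our only
use of an unrefereed result.

\begin{cor}\label{cor:limit}
Grant the density theorem {\rm(\ref{density})} of \cite{oa1}.  If
$\varphi:\Z_{\ge0}\to\mathbf C$ satisfies $\varphi(r)\ll B^r$ for some $1<B<7+4\sqrt3$,
then the average of $\varphi(\ran(E_D))$ over square-free $|D|\le X$ tends to
$(\varphi(0)+\varphi(1))/2$.  In particular the average of $z^{\ran(E_D)}$ tends to
$(1+z)/2$ for $|z|<7+4\sqrt3$.
\end{cor}

\begin{quest}
Does the Main Theorem hold unconditionally for every $B>1$?
\end{quest}

For the Mordell--Weil rank all exponential moments are bounded; see
\cite[\S1.1]{oa2}, where this is derived from work of Koymans and Smith.  We do not
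reach this for the analytic rank.  Keeping a single term of the sum, one sees that an
affirmative answer implies $\ran(E_D)=o(\log|D|)$, and to our knowledge even that is
open.  Remark \ref{rem:limit} explains why our argument stops at $7+4\sqrt3$.

\begin{remark}
A zero of order $R$ makes the coefficients of $L(E_D,s)$, suitably smoothed, orthogonal
to all polynomials in $\log n$ of degree less than $R$.  In \cite{oa2} such a relation
is used with a monomial.  We use products of Chebyshev polynomials chosen according to
the twist, in the spirit of the bounds of Borwein, Erd\'elyi and K\'os \cite{bek} for
multiple zeros of polynomials.  From \cite{oa2} we also borrow the idea of shortening
the mollifier as $n$ approaches the square root of the conductor.  The material of
\S\ref{sec:poisson} is in substance due to Li \cite{li} and, for general level, to
\cite{oa2}; we prove the form that we need.  In \S\ref{sec:sieve} we remove the factor
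$(MN)^\epsilon$ from Heath-Brown's quadratic large sieve \cite{hb95} when
$N\le M^{1-\epsilon}$, following his recursive strategy.  The preprint \cite{dyadic}
removes this factor on dyadic intervals.  We do not use that result, since we cannot
afford the logarithm lost in summing over such intervals.
\end{remark}

\section{Chebyshev polynomials}\label{sec:cheb}

Put $h=\arccosh2=\log(2+\sqrt3)=1.3169\ldots$, so that $e^{2h}=7+4\sqrt3$.  For
$b\in[\frac16,1]$, a probability measure $\sigma$ on $[\frac16,1]$ and real $\nu$, define
$$
g_b(\nu)=\arccosh\frac1b-\arccosh\max\Bigl(1,\frac{1-\nu}b\Bigr),
\qquad
g_\sigma=\int g_b\,d\sigma(b).
$$
These functions are non-decreasing in $\nu$ and vanish at $\nu=0$.  For $|\nu|\le3$,
$g_b(\nu)$ is H\"older continuous of exponent $1/2$ in $(b,\nu)$, with an absolute
constant.  Write $\nu^*=\min(\nu,2-\nu)$.  The Chebyshev polynomials $T_n$ satisfy
\begin{equation}\label{cheb}
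|T_n((1-\nu)/b)|\le2e^{-ng_b(\nu^*)}\,T_n(1/b).
\end{equation}

\begin{lem}\label{lem:pack}
Let $S:\{0,\frac1J,\frac2J,\ldots,1\}\to[0,h]$ satisfy $S(\nu)+S(\nu')\le S(\nu+\nu')$
whenever $\nu+\nu'\le1$.  Then $S\le g_\sigma$ for some $\sigma$.
\end{lem}

\begin{proof}
Note that $S(0)=0$.  The vectors $(g_\sigma(j/J))_{1\le j\le J}$ form a compact convex
set.  If the Lemma fails, a hyperplane strictly separates this set from the set of
vectors that are $\ge S$.  Approximating its coefficients by rationals and scaling, we
find integers $n_\nu\ge0$, for $\nu=\frac1J,\ldots,1$, such that
\begin{equation}\label{separate}
\sum n_\nu S(\nu)>hJ+\sum n_\nu g_\sigma(\nu)\qquad\text{for all $\sigma$.}
\end{equation}
Take $n_\nu$ items of size $\nu$, and pack them into bins of capacity $1$ by the first
fit decreasing rule \cite{bins}.  That is, fill one bin at a time, always adding the
largest remaining item that fits.  The sum of $S$ over any bin is at most $h$.  Call a
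bin \textit{regular} if there is a next bin and the two begin with items of equal size.
At most $J$ bins are not regular.  So (\ref{separate}) is contradicted once we find
$\sigma$ such that the sum of $g=g_\sigma$ over every regular bin is at least $h$.

Let $x$ be the size of the first item in the last bin.  A regular bin begins with
$k=\lfloor1/\nu\rfloor$ items of some size $\nu\ge x$, and its items of size $\ge x$
have total size $>1-x$.

If $x\le\frac16$, define $\sigma$ by $\sigma([\frac16,b])=\sqrt{(36b^2-1)/35}$.  For
$0<\nu<\frac56$,
$$
g'(\nu)=\frac6{\sqrt{35}}\int_{1/6}^{1-\nu}
\frac{b\,db}{\sqrt{b^2-1/36}\,\sqrt{(1-\nu)^2-b^2}}=\frac{3\pi}{\sqrt{35}}.
$$
Thus $g(\nu)=\frac{3\pi}{\sqrt{35}}\min(\nu,\frac56)$, and the sum over a regular bin is
at least $\frac{5\pi}{2\sqrt{35}}>1.327$.

If $x>\frac16$, use the table below.  Here $[b]$ is the unit mass at $b$, and the
values of $g$ are rounded down.
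\begin{center}\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|l|l}
$x$&$\sigma$&$\nu:g(\nu)$\\ \hline
$(\frac25,1]$&$[\frac12]$&$\frac12:h,\quad\frac25:.694$\\ \hline
$(\frac13,\frac25]$&$.6[\frac25]+.4[\frac23]$&$\frac35:1.325,\quad\frac13:.665$\\ \hline
$(\frac14,\frac13]$&$.46[\frac13]+.06[\frac12]+.30[\frac23]+.18[\frac34]$&
 $\frac23:1.321,\quad\frac12:.879,\quad\frac13:.668,\quad\frac14:.448$\\ \hline
$(\frac15,\frac14]$&$.26[\frac14]+.38[\frac12]+.11[\frac58]$&
 $\frac34:1.336,\quad\frac12:.994,\quad\frac38:.665,$\\
&$\quad{}+.11[\frac34]+.14[\frac45]$&
 $\frac13:.568,\quad\frac14:.444,\quad\frac15:.342$\\ \hline
$(\frac16,\frac15]$&$.17[\frac15]+.59[\frac12]$&
 $\frac45:1.330,\quad\frac12:1.064,\quad\frac25:.663,\quad\frac13:.542,$\\
&$\quad{}+.07[\frac{11}{15}]+.17[\frac56]$&
 $\frac4{15}:.445,\quad\frac14:.408,\quad\frac15:.332,\quad\frac16:.288$
\end{tabular}
\end{center}
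In the first row, a regular bin has an item of size $>\frac12$ or two of size
$>\frac25$.  In the second, it has an item of size $>\frac35$ or two of size $>\frac13$.
In the other rows $\frac1{r+1}<x\le\frac1r$ with $r=3,4,5$, and $k\le r$.  Either the
first $k$ items have total size $>1-\frac1r$, or the bin has a further item of size
$>\frac1{r+1}$.  Since $\nu>\frac1{k+1}$, it is enough that
$$
r\,g\Bigl(\frac1{r+1}\Bigr),\qquad
k\,g\Bigl(\frac{r-1}{rk}\Bigr),\qquad
k\,g\Bigl(\frac1{k+1}\Bigr)+g\Bigl(\frac1{r+1}\Bigr)\qquad(1\le k<r)
$$
all be at least $h$.  By the table each of them exceeds $1.32$.
\end{proof}

\begin{lem}\label{lem:poly}
Let $0<\epsilon<\frac14$, let $\delta=1/J$ with $6\mid J$, and let
$g=(1-2\epsilon)g_\sigma$.  For every $R\ge1$ there is a polynomial $P$ of degree at
most $(1-\epsilon)R$, with $P(0)=1$ and all roots in $[\delta,2]$, such that
$P(\nu)\ll e^{-\epsilon R\nu/2}$ on $[0,2]$ and
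$$
P(\nu)\ll_\delta\exp\bigl(-R[\,g(\nu^*)+\epsilon\nu/2-O(\sqrt\delta)\,]\bigr)
\qquad(0\le\nu\le5/2).
$$
The constant in $O(\sqrt\delta)$ is absolute.
\end{lem}

\begin{proof}
Move each point of $[\frac16,1]$ to a nearest point of
$\delta\Z\cap[\frac16,1-\delta]$.  This makes $\sigma$ discrete and changes $g$ by
$O(\sqrt\delta)$.  With $n_b=\lfloor(1-2\epsilon)R\,\sigma(\{b\})\rfloor$, take
$$
P(\nu)=\Bigl(1-\frac\nu2\Bigr)^{\lfloor\epsilon R\rfloor}
\prod_b\frac{T_{n_b}((1-\nu)/b)}{T_{n_b}(1/b)}.
$$
Each quotient has modulus at most $1$ on $[0,2]$, and $|1-\nu/2|\le e^{-\nu/2}$ on
$[0,5/2]$.  Now apply (\ref{cheb}).
\end{proof}

\begin{remark}\label{rem:limit}
Among polynomials of degree $n$ bounded by $1$ on $[\frac12,\frac32]$, the largest value
at $0$ is $T_n(2)\asymp e^{hn}$.  Taking $S$ to be zero on $[0,\frac12]$ and constant on
$(\frac12,1]$, with $J$ large, we see that $h$ cannot be increased in Lemma
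\ref{lem:pack}.  In the next section this $S$ corresponds to twists whose Dirichlet
polynomials are large only at lengths beyond $X^{1/2}$, where we control no moment
higher than the second.
\end{remark}

\section{Moments of analytic rank}\label{sec:moments}

Let $X\ge3$ and $\cL=\log X$.  Let $\cD(X)$ be the set of square-free $D$ with
$|D|\le X$ and $N_{E_D}\le X^2$; recall that $N_{E_D}\ll D^2$.  Write $\cN_D(T)$ for the
number of non-trivial zeros of $L(E_D,s)$ in $|s-1|\le T$.  By
\cite[Proposition 5.7]{ik},
\begin{equation}\label{count}
\cN_D(T)\ll T\log(2|D|T)\qquad(T\ge1).
\end{equation}

\begin{prop}\label{prop:tail}
Fix $1<B<e^{2h}$.  There is $\varrho>0$ such that, for every integer $R\ge0$, the number
of $D\in\cD(X)$ with
\begin{equation}\label{many}
\cN_D\bigl(\min(1,\varrho R/\cL)\bigr)\ge R
\end{equation}
is $\ll XB^{-R}$.
\end{prop}

\begin{proof}[Deduction of the Main Theorem]
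Apply the Proposition with a number between $B$ and $e^{2h}$, and let $R_D$ be the
largest $R$ satisfying (\ref{many}).  Then $\sum_{D\in\cD(X)}B^{R_D}\ll X$.  If $T\le1$
and $\cN_D(T)\ge T\cL/\varrho$, then $R=\cN_D(T)$ satisfies (\ref{many}).  Hence
$\cN_D(T)\le R_D+T\cL/\varrho$ for $T\le1$.  With (\ref{count}) this gives, for any
$x\ge3$,
$$
Z_D(x)=\int_0^1\cN_D\Bigl(\frac2{\sqrt u\log x}\Bigr)du
\le R_D+O\Bigl(\frac{\log X}{\log x}\Bigr).
$$
So the sum of $B^{Z_D(x)}$ over $\cD(X)$ is $\ll X\exp(O(\log X/\log x))$.  Every
$0<|D|\le X$ has the form $D_0\ell^2$ with $D_0\in\cD(cX/\ell^2)$, where $c\ge3$ depends
only on $E$, and $Z_D=Z_{D_0}$.  Summing over $\ell\le\sqrt X$ finishes the proof.
\end{proof}

We turn to Proposition \ref{prop:tail}.  Let $a_n(E)$ be the coefficients of $L(E,s)$.
Put $\lambda^+(n)=a_n(E)/\sqrt n$ if $(n,2N_E)=1$ and $\lambda^+(n)=0$ otherwise, and let
$\lambda^-$ be the Dirichlet inverse of $\lambda^+$.  Both are bounded by the divisor
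function.  For square-free $D$,
$$
L_D(s):=\sum_n\lambda^+(n)\leg Dn n^{-s}
$$
is $L(E_D,s+\frac12)$ with the Euler factors at $p\mid2N_E$ removed.  Fix a large integer
$m$ and, suppressing $D$ from the notation, put
$$
A^\pm(\nu)=\frac1{m!}\sum_n\frac{\lambda^\pm(n)}{\sqrt n}\leg Dn
\Bigl(\nu-\frac{\log n}\cL\Bigr)_+^m,
\qquad
a^\pm(\nu)=\int_0^\nu|A^\pm(t)|\,dt.
$$
The Laplace transform $\int A^\pm(\nu)e^{-z\nu}d\nu$ is
$z^{-m-1}L_D(\frac12+z/\cL)^{\pm1}$ for large $\operatorname{Re}z$.  Therefore
\begin{equation}\label{inverse}
(A^+*A^-)(\nu)=\frac{\nu_+^{2m+1}}{(2m+1)!},
\qquad
a^+(\nu)a^-(\nu)\ge\frac{\nu^{2m+2}}{(2m+2)!}\quad(\nu\ge0).
\end{equation}
The small primes make $A^+$ and $A^-$ fluctuate in opposite directions, so we normalize
each by the other.  For a fixed small $\delta>0$, set
\begin{align*}
U(\nu)&=1+a^-(\delta)a^+(\nu)+a^+(\delta)a^-(\nu),\\
U^*&=1+a^-(\delta)\int_0^2|A^+(\nu)|\exp(-X^{\nu-1})\,d\nu.
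\end{align*}
The proof of the next result occupies \S\S\ref{sec:mean}--\ref{sec:sieve}.

\begin{prop}\label{prop:mean}
Fix an integer $l\ge3$ and $0<\delta\le1/(4l)$, and fix $m$ sufficiently large in terms
of $\delta$.  If $\nu_1,\ldots,\nu_r\ge0$ and $\sum(\nu_i+2\delta)\le1$, then
$$
\sum_{D\in\cD(X)}\prod_{i=1}^rU(\nu_i)^2\ll X.
\qquad\text{Moreover,}\quad
\sum_{D\in\cD(X)}(U^*)^{2l/(l+1)}\ll X.
$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Choose $0<\epsilon<\frac14$ and $l\ge3$ with $\frac{2l}{l+1}(1-2\epsilon)h\ge\log B$.
Next choose $\eta>0$ small in terms of $\epsilon$; then $\delta=1/J$, with $6\mid J$,
small in terms of $\epsilon,\eta,l$; then $m$.  Put $\varrho=\delta^2$.  The constants
in $O(\sqrt\delta)$ and $O(\sqrt\eta)$ below are absolute.  We may assume that $R$ is
large and, by (\ref{count}), that $R\ll\cL$.  Thus $X$ is large too.  Call a quantity
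\textit{negligible} if it is $\ll\exp(-X^{c})$ for a fixed $c>0$.

\step{Step I.} \textit{The exceptional twists.}
For $\nu\in\delta\Z\cap[0,1]$, let $S(\nu)$ be the maximum of $R^{-1}\sum\log U(\nu_i)$
over all lists, possibly empty, of $\nu_i\in\delta\Z_{\ge0}$ with
$\sum(\nu_i+2\delta)\le\nu$.  Increase $S(1)$ to $R^{-1}\log U^*$ if the latter is
larger.  Then $S$ is non-negative and superadditive.  There are $O(1)$ lists, so by
Proposition \ref{prop:mean} we have $S(1)\le(1-2\epsilon)h$ for all but $O(XB^{-R})$ of
the $D\in\cD(X)$.

Suppose that one of these remaining $D$ satisfies (\ref{many}); we shall reach a
contradiction.  Lemma \ref{lem:pack} gives $g=(1-2\epsilon)g_\sigma$ with $S\le g$.
Rounding up to multiples of $\delta$, we get
\begin{equation}\label{good}
U^*\le e^{Rg(1)},\qquad
U(\nu)U(\nu')\le e^{Rg(\nu+\nu'+6\delta)}
\quad(\nu,\nu'\ge0,\ \nu+\nu'\le1-6\delta).
\end{equation}
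Let $P$ be the polynomial attached to $g$ by Lemma \ref{lem:poly}.

\step{Step II.} \textit{Moving the zeros to the center.}
By the functional equation we can select $R'\in\{R-1,R\}$ non-trivial zeros $1+z_j/\cL$
such that $|z_j|\le\delta^2R$ and the multiset $\{z_j\}$ is symmetric about $0$.  The
function
$$
\frac{L(E_D,1+z/\cL)}{L_D(\frac12+z/\cL)}\prod_j\frac z{z-z_j}
$$
and its reciprocal are the Laplace transforms of measures $\kappa^+$ and $\kappa^-$ on
$[0,\infty)$.  Indeed, the finitely many Euler factors and their inverses correspond to
measures of bounded total variation, while $z/(z-z_j)$ and $(z-z_j)/z$ correspond to
$[0]+z_je^{z_j\nu}d\nu$ and $[0]-z_j\,d\nu$.  It follows that
$\int e^{-\delta R\nu}|d\kappa^\pm|\ll(1+2\delta)^R$.  In particular
$|\kappa^\pm|([0,2])\ll e^{4\delta R}$.

Put $G^\pm=\kappa^\pm*A^\pm$.  Then $G^+*G^-=A^+*A^-$, and trivially
$G^\pm(\nu)\ll X^{O(1+\nu)}$.  Let $w(\nu)=\frac d{d\nu}\exp(-X^{-\nu})$.  This is a
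probability density whose two-sided Laplace transform is $\Gamma(1+z/\cL)$.  So
$F:=w*G^+$ has Laplace transform
$$
\widehat F(z)=\Gamma(1+z/\cL)\,L(E_D,1+z/\cL)\,z^{R'-m-1}\prod_j(z-z_j)^{-1}.
$$
This is entire, decays rapidly in vertical strips, and vanishes to order at least
$R-m-2>\deg P$ at $0$.  Define $\nu_0\le1$ by $X^{\nu_0}=\sqrt{N_{E_D}}/2\pi$.  The
functional equation says that $e^{\nu_0z}\widehat F(z)$ is even or odd, whence
\begin{equation}\label{symmetry}
|F(2\nu_0-\nu)|=|F(\nu)|.
\end{equation}
Our mollifier is $G_\eta:=G^-\mathbf1_{[0,\eta]}$.  The Laplace transform of
$H:=F*G_\eta$ is $\widehat F$ times an entire function, so
\begin{equation}\label{orthogonal}
\int_{-\infty}^\infty H(\nu)P(\nu)\,d\nu=0.
\end{equation}

We record some bounds for $F$ and $G_\eta$.  By the definition of $w$,
$$
\int_{-\infty}^\nu|F|\le\int_0^\infty|G^+(t)|\exp(-X^{t-\nu})\,dt.
$$
For $\nu\le-\delta$ this is $\ll\exp(-X^{|\nu|/2})$.  For $-\delta\le\nu\le1$ the range
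$t>\nu+\delta$ is negligible.  Since $\exp(-X^{t-1})$ decreases in $t$, we obtain
\begin{equation}\label{Fbound}
a^-(\delta)\int_{-\infty}^\nu|F|\ll e^{4\delta R}\min\bigl(U(\nu+\delta),U^*\bigr)
\ll e^{R(g(\nu)+O(\sqrt\delta))}\qquad(-\delta\le\nu\le1).
\end{equation}
The last step is (\ref{good}), applied to $U(\nu+\delta)$ if $\nu\le1-7\delta$ and to
$U^*$ otherwise.  Likewise
\begin{equation}\label{Gbound}
a^+(\delta)\int_0^\nu|G_\eta|\ll e^{4\delta R}U(\nu)\qquad(0\le\nu\le2).
\end{equation}
When (\ref{Fbound}) and (\ref{Gbound}) are multiplied, the factor
$a^+(\delta)a^-(\delta)$ may be dropped, by (\ref{inverse}).

\step{Step III.} \textit{Evaluation of {\rm(\ref{orthogonal})}.}
Because $P(0)=1$ and the roots of $P$ lie in $[\delta,2]$, we have $P\ge0$ on
$(-\infty,\delta]$, $P\ge\frac12$ on $[0,\delta/2R]$, and
$|P(\nu)|\le e^{R|\nu|/\delta}\le X^{O(|\nu|)}$ everywhere.  We consider four ranges.

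(a) $\nu\le\eta/2$.  Let $H_0=w*A^+*A^-$.  The function $G^+*(G_\eta-G^-)$ is supported
on $[\eta,\infty)$, so $H(\nu)-H_0(\nu)\ll\exp(-X^{(\eta-\nu)/2})$.  We may thus replace
$H$ by $H_0$ with negligible error.  Since $w$ has mass $e^{-1}$ on $(-\infty,0]$,
(\ref{inverse}) shows that $\nu_+^{2m+1}\ll H_0(\nu)\ll1$ in this range.  Hence
$$
\int_{-\infty}^\delta H_0P\gg R^{-2m-2},
\qquad
\int_\delta^{\eta/2}|H_0P|\ll e^{-\epsilon\delta R/2}.
$$

(b) $\eta/2\le\nu\le1/2$.  With $\nu'$ running through $\delta\Z\cap[0,\eta]$,
$$
\int_\nu^{\nu+\delta}|H|\le
\sum_{\nu'}\int_{\nu'}^{\nu'+\delta}|G_\eta|\int_{-\infty}^{\nu+\delta-\nu'}|F|.
$$
The terms with $\nu'>\nu+2\delta$ are negligible.  Each of the others is
$$
\ll e^{8\delta R}U(\nu'+\delta)U(\nu+2\delta-\nu')\le e^{R(g(\nu)+O(\sqrt\delta))},
$$
by (\ref{Fbound}), (\ref{Gbound}) and (\ref{good}).  By Lemma \ref{lem:poly} this range
contributes $\ll e^{-R(\epsilon\eta/4-O(\sqrt\delta))}$.

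(c) $1/2\le\nu\le2+2\eta$.  A point $t\le\nu_0$ equals $t^*$, and for $t>\nu_0$ we have
$2\nu_0-t\le t^*$.  So (\ref{symmetry}) and the same three estimates give
$$
\int_\nu^{\nu+\delta}|H|\le2\int_0^\eta|G_\eta|
\int_{-\infty}^{\min(1,\,\nu^*+2\eta)}|F|\ll e^{R(g(\nu^*)+O(\sqrt\eta))}.
$$
This range contributes $\ll e^{-R(\epsilon/4-O(\sqrt\eta))}$.

(d) $\nu\ge2+2\eta$.  By (\ref{symmetry}),
$\int_\nu^\infty|H|\ll X^{O(1)}\exp(-X^{(\nu-2-\eta)/2})$, so the contribution is
negligible.

By the choice of $\eta$ and $\delta$, the integral in (\ref{orthogonal}) is a positive
quantity $\gg R^{-2m-2}$ plus terms that decay exponentially in $R$.  For large $R$ it
cannot vanish.
\end{proof}

\section{Proof of the Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:moment}]
Apply the Main Theorem with $B=e^t$, $t=2.6<2h$, and put $c=C\log X/(t\log x)$.  Then
$\sum_De^{t(Z_D(x)-c)}\le X$.  For all real $u$ we have
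$u_+^k\le(k/et)^ke^{tu}\le(k/7)^ke^{tu}$.  Take $u=Z_D(x)-c$ and use Minkowski's
inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
We may assume that $x:=X^{2/A}\ge3$, as otherwise only finitely many $D$ and finitely
many zeros are involved.  Each zero in the given disc has weight $1$ in $Z_D(x)$.  Apply
the Main Theorem with $B=13.9>e^{2.63}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
Choose $p>1$ with $B^p<7+4\sqrt3$.  By the Main Theorem,
$\sum_D|\varphi(\ran(E_D))|^p\ll X$.  By (\ref{density}) there are $o(X)$ square-free
$|D|\le X$ with $\ran(E_D)\ge2$, and by H\"older's inequality they contribute $o(X)$.
The other twists give the stated limit.
\end{proof}

\section{Mollified mean values}\label{sec:mean}

Here we reduce Proposition \ref{prop:mean} to two estimates for character sums, to be
proved in sections \ref{sec:poisson} and \ref{sec:sieve}.  Fix an even, non-negative,
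smooth, compactly supported function $W$ with $W\ge1$ on $[-1,1]$.  Fix also a smooth
$\phi$ supported on $[1,4]$ with $\sum_{i\in\Z}\phi(2^iu)=1$ for $u>0$.  Write
$\mathbf E$ for the mean value of a periodic function of $D\in\Z$.

\begin{prop}\label{prop:poisson}
There is an absolute constant $C_0$ with the following property.  Let $M,N\ge1$, and let
$\ell\ge1$ be odd.  Let $V$ be smooth, with $V(u)=0$ for $u>\log N$ and $|V^{(j)}|\le1$
for $0\le j\le C_0$.  Put
$Q_t(D)=\sum_n\lambda^+(n)(\frac Dn)n^{-1/2-it}V(\log n)$.  Then
$$
\sum_{D\in\Z}W\Bigl(\frac DM\Bigr)\leg D\ell|Q_0(D)|^2
=M\Bigl(\int W\Bigr)\mathbf E\Bigl[\leg D\ell|Q_0(D)|^2\Bigr]
+O(\ell^2N\log^{C_0}3N).
$$
\end{prop}

\begin{prop}\label{prop:sieve}
Fix $\theta<1$.  For $M\ge1$ and any complex numbers $a_n$,
$$
\sumf_{1\le m\le M}\Bigl|\sums_{n\le M^\theta}a_n\leg mn\Bigr|^2
\ll_\theta M\sum_n|a_n|^2.
$$
\end{prop}

A function $A$ of $D$ that depends on finitely many symbols $(\frac Dp)$, $p$ odd, has a
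unique expansion $A(D)=\sum a_{e,n}\mathbf1_{e\mid D}(\frac Dn)$ over coprime odd
square-free $e,n\ge1$.  Define a norm by
$$
\|A\|_*=\sum_ee^{-1/2}\Bigl(\sum_n|a_{e,n}|^2\Bigr)^{1/2}.
$$
It is multiplicative on products of functions of disjoint sets of primes, and
$\mathbf E|A|^2\le\|A\|_*^2$.  Put also
$\|A\|_q=(X^{-1}\sum_{D\in\cD(X)}|A(D)|^q)^{1/q}$.  If $A$ is a linear combination of
symbols $(\frac Dn)$ with odd $n\le X^{1-\delta}$, then $a_{e,n}=0$ unless
$en\le X^{1-\delta}$.  Applying Proposition \ref{prop:sieve} for each $e$, with $M=X/e$,
we get for such $A$
\begin{equation}\label{transfer}
\|A\|_2\ll\|A\|_*.
\end{equation}
Let $\cP(z)$ be the product of the Euler factors of $L_D(\frac12+z/\cL)$ over
$p\le X^2$.  For $\nu\le2$ and any $c>0$,
\begin{equation}\label{perron}
A^\pm(\nu)=\frac1{2\pi i}\int_{(c)}\cP(z)^{\pm1}e^{\nu z}\frac{dz}{z^{m+1}}.
\end{equation}

\begin{lem}\label{lem:euler}
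Let $z_1,z_1',\ldots,z_r,z_r'$ have non-negative real parts, and put
$Z=2+\sum(|z_i|+|z_i'|)$.  Then $\|\prod_i\cP(z_i)/\cP(z_i')\|_*\le Z^{O_r(1)}$.
\end{lem}

\begin{proof}
Let $t_p=\min(1,Z\log p/\cL)$, so that $p^{-jz_i/\cL}-p^{-jz_i'/\cL}\ll jt_p$.  The factor
at $p$ is $1$ if $p\mid D$.  Otherwise, on expanding its logarithm, we see that it is
$1+\beta_p(\frac Dp)+O_r(t_p/p)$ with $\beta_p\ll_rt_p/\sqrt p$ independent of $D$.  So
its norm is $1+O_r(t_p/p)$.  Finally, $\sum_{p\le X^2}t_p/p\le\log Z+O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
Below, $C$ denotes a sufficiently large constant depending on $\delta$ but not on $m$.

\step{Products of short sums}
Expand $\prod U(\nu_i)$ and apply Minkowski's inequality.  It then suffices to bound
$\|\prod_iA^+(t_i)A^-(t_i')\|_2$ for products of at most $1/\delta$ pairs with
$t_i,t_i'\ge0$ and $\sum(t_i+t_i')\le1-\delta$.  By (\ref{transfer}), (\ref{perron}) with
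$c=1$, and Lemma \ref{lem:euler}, this is $O(1)$ once $m>C$.

\step{The long sum}
Let $q=2l/(l+1)$.  By Minkowski's inequality it suffices to show that
\begin{equation}\label{long}
\|A^+(\nu)A^-(t)\|_q\ll1+X^{\nu-1}\qquad(0\le\nu\le2,\ 0\le t\le\delta).
\end{equation}
Write $A^+(\nu)=\sum_\xi A_\xi$ over $\xi=1,\frac12,\frac14,\ldots$, where $A_\xi$ carries
the extra weight $\phi((\nu-\log n/\cL)/\xi)$.  Then $A_\xi$ involves only
$n\le X^{\nu-\xi}$, and
$$
A_\xi=\frac{\xi^{m+1}}{2\pi i}\int_{(0)}\cP(z)e^{\nu z}\widehat\phi_m(\xi z)\,dz,
$$
where $\widehat\phi_m$ is the Laplace transform of $u^m\phi(u)/m!$.  By (\ref{inverse}) we
have $1\ll\xi^{-2m-2}a^-(\delta\xi)a^+(\delta\xi)$ for every $D$.  Insert this and use
H\"older's inequality with $\frac1q=\frac12+\frac1{2l}$:
\begin{equation}\label{holder}
\|A_\xi A^-(t)\|_q\ll\xi^{-2m}\sup_{0\le t',t''\le\delta\xi}
\|A_\xi A^-(t')\|_2\,\|A^+(t'')A^-(t)\|_{2l}.
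\end{equation}
Use (\ref{perron}) with $c=1/\xi$ for $A^-(t')$ and $A^+(t'')$, and with $c=1$ for
$A^-(t)$.  Lemma \ref{lem:euler} gives
$$
\|A_\xi A^-(t')\|_*\ll\xi^{2m-C},\qquad
\|(A^+(t'')A^-(t))^l\|_*\ll\xi^{lm-C}.
$$
Since $2l\delta\le\frac12$, (\ref{transfer}) shows that the last factor in (\ref{holder})
is $\ll\xi^{m-C}$.

For the other factor, extend the sum to all $D\in\Z$ with weight $W(D/X)$.  We have
$|A^-(t')|^2=\sum c_\ell(\frac D\ell)$ with odd $\ell\le X^{2\delta\xi}$ and
$\sum|c_\ell|\ll\xi^{2m}X^{2\delta\xi}$.  The weight in $A_\xi$ and its first $C_0$
derivatives in $\log n$ are $\ll\xi^{m-C_0}$.  So Proposition \ref{prop:poisson} gives
$$
\|A_\xi A^-(t')\|_2^2\ll\|A_\xi A^-(t')\|_*^2
+\xi^{4m-2C_0}X^{\nu-1-\xi+6\delta\xi}\cL^{C_0}.
$$
Here $6\delta\le\frac12$ and $X^{-\xi/2}\cL^{C_0}\ll\xi^{-C_0}$.  Thus
$\|A_\xi A^-(t')\|_2\ll\xi^{2m-C}(1+X^{\nu-1})$, and (\ref{holder}) is
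$\ll\xi^{m-2C}(1+X^{\nu-1})$.  For $m>2C$ we may sum over $\xi$ to get (\ref{long}).
\end{proof}

\section{Poisson summation}\label{sec:poisson}

We now prove Proposition \ref{prop:poisson}, using Li's device of enlarging the family
by squares of primes.  We need two known results.  The first is Heath-Brown's inequality
\cite[Theorem 1]{hb95}, which by quadratic reciprocity may be written
\begin{equation}\label{HB}
\sumf_{|m|\le M}\Bigl|\sums_{n\le N}a_n\leg mn\Bigr|^2
\ll_\epsilon(MN)^\epsilon(M+N)\sum_n|a_n|^2.
\end{equation}
The second is Soundararajan's form of Poisson summation (\cite{sound}; see
\cite[Lemmas 2.2, 2.3]{li}).  For odd $n\ge1$, with $\widehat W$ the Fourier transform,
$$
\sum_DW\Bigl(\frac DM\Bigr)\leg Dn
=\frac Mn\sum_{k\in\Z}G_k(n)\widehat W\Bigl(\frac{kM}n\Bigr).
$$
Here $G_k$ is multiplicative, $|G_k(n)|\le n$, and $G_0(n)/n=\mathbf E(\frac Dn)$.  Further,
$G_k(p)=(\frac kp)\sqrt p$; $G_k(p^2)=-p$ if $p\,\|\,k$; and $G_k(p^j)=0$ if $j>v_p(k)+1$.

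For $0<\alpha\le\frac1{20}$, write $T=1+|t|$ and define
$$
\Lambda_\alpha=\sup_{K\ge1,\ t\in\mathbf R}K^{-1-10\alpha}T^{-13}
\sumf_{|k|\le K}|L_k(\tfrac12+\alpha+it)|^2.
$$
Implied constants are independent of $\alpha$, and $C$ is now absolute.

\step{The non-zero frequencies}
Consider the sum in Proposition \ref{prop:poisson} with $Q_t$ in place of $Q_0$.  Open
the square and apply Poisson summation.  The frequency $k=0$ gives the main term.  We
claim that the others contribute
\begin{equation}\label{offdiag}
\ll\ell^2\alpha^{-C}N^{1+2\alpha}(N^2/M)^{10\alpha}T^{13}\Lambda_\alpha.
\end{equation}

Write $k=k_1k_2^2$ with $k_1$ square-free, and define $Y_k$ by
$$
\sum_{n_1,n_2}\frac{\lambda^+(n_1)\lambda^+(n_2)}{n_1^{s_1}n_2^{s_2}}\,
\frac{G_k(\ell n_1n_2)}{\sqrt{\ell n_1n_2}}=L_{k_1}(s_1)L_{k_1}(s_2)Y_k(s_1,s_2).
$$
Let $\operatorname{Re}s_i\ge\frac12+\alpha$.  At $p\nmid\ell k_2$ the Euler factor of $Y_k$
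is $1+O(p^{-1-2\alpha})$, since the linear terms cancel if $p\nmid k_1$ and are absent if
$p\mid k_1$.  At $p\mid\ell k_2$ it is $O(p^{v_p(\ell)/2}(v_p(k)+2)^4)$.  So $Y_k$ is
holomorphic there, and $Y_k\ll\alpha^{-C}\ell k_2^{1/2}$.

Use $\phi$ to localize to $n_i\asymp N_i\ll N$, and put $K_0=\ell N_1N_2/M$.  Apply Mellin
inversion in $n_1,n_2$ to the localized weight
$(n_1n_2)^{-1/2}V(\log n_1)\overline V(\log n_2)\widehat W(kM/\ell n_1n_2)$, and move to
$\operatorname{Re}s_i=\frac12+\alpha$.  If $C_0$ is large, integration by parts in the
Mellin transform shows that the frequency $k$ contributes
$$
\ll\frac{\alpha^{-C}M\sqrt{\ell k_2}\,(N_1N_2)^{\alpha-1/2}}{(1+|k|/K_0)^2}
\int\frac{|L_{k_1}(\frac12+\alpha+it+iu)|^2}{(1+|u|)^{15}}\,du.
$$
Summing over dyadic ranges of $k_1$ and then over $k_2$, we get
$$
\ll\alpha^{-C}M\sqrt\ell\,(N_1N_2)^{\alpha-1/2}T^{13}\Lambda_\alpha
\sum_{k_2\ge1}k_2^{1/2}(K_0/k_2^2)^{1+10\alpha}.
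$$
Summation over $N_1,N_2$ now gives (\ref{offdiag}).

\step{A bound for $\Lambda_\alpha$}
Put $Q(D;N,t)=\sum_n\lambda^+(n)(\frac Dn)n^{-1/2-it}\phi(4n/N)$.  Let $k$ be square-free
with $|k|\le K$, and let $p$ be a prime or $1$.  The approximate functional equation
\cite[Theorem 5.3, Proposition 5.4]{ik} writes $L(E_k,1+\alpha+it)$ as the sum of two
series $\sum a_n(E_k)n^{-1\mp it}w_\pm(n)$, where
$y^jw_\pm^{(j)}(y)\ll_j(1+y/KT)^{-3}$.  Factor $n=bn'$, where $b$ is composed of the primes
dividing $2N_Ep$ and $n'$ is prime to these.  The sum of $|a_b(E_k)|/b$ is bounded
uniformly in $p$.  A dyadic partition and Mellin inversion in $n'$ therefore give
\begin{equation}\label{afe}
L_k(\tfrac12+\alpha+it)\ll\sum_{N=2,4,8,\ldots}\Bigl(1+\frac N{KT}\Bigr)^{-3}
\int\frac{|Q(kp^2;N,t+u)|}{(1+|u|)^{10}}\,du.
\end{equation}
Take $p=1$, separate the square part of $n$, and apply (\ref{HB}).  This shows that the
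sum defining $\Lambda_\alpha$ is $\ll_\epsilon(KT)^{1+\epsilon}$, so
$\Lambda_\alpha<\infty$.

Next let $p$ run through the primes in $[P,2P]$, where $P\ge2$.  The integers $kp^2$ are
distinct and at most $M=4KP^2$ in absolute value.  Also
$\mathbf E|Q(D;N,t)|^2\le\sum_{r\le N}d_4(r^2)/r\ll\log^{10}2N$, with $d_4$ the fourfold
divisor function.  By (\ref{afe}), Minkowski's inequality and (\ref{offdiag}),
$$
\frac P{\log P}\sumf_{|k|\le K}|L_k(\tfrac12+\alpha+it)|^2
\ll KP^2\log^{12}(2KT)+\alpha^{-C}K^{1+12\alpha}T^{16}\Lambda_\alpha.
$$
Choose $P^{1/2}=C_1\alpha^{-C}K^{2\alpha}T^3$ with $C_1$ a large constant.  Since
$\log^{12}(2KT)\ll\alpha^{-12}(KT)^{2\alpha}$, we get
$\Lambda_\alpha\le O(\alpha^{-4C-12})+\frac12\Lambda_\alpha$.  Hence
$\Lambda_\alpha\ll\alpha^{-4C-12}$.  Proposition \ref{prop:poisson} follows from
(\ref{offdiag}) with $t=0$ and $\alpha=1/(20\log3N)$.\qed

\section{Proof of Proposition \ref{prop:sieve}}\label{sec:sieve}

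The notation of this section is independent of the earlier ones.  An integer is
\textit{$z$-rough} if it has no prime factor less than $z$, and $\omega(n)$ is the number
of prime factors of $n$.  Let $N=M^\theta$ and $A(m)=\sum^*_{n\le N}a_n(\frac mn)$.  We
normalize $\sum|a_n|^2=1$ and put $a_n=0$ for all other $n$.  Call $\theta<1$
\textit{admissible} if
\begin{equation}\label{admissible}
\sumf_{\substack{1\le m\le M\\ m\ z\text{-rough}}}|A(m)|^2\ll_\theta\frac M{\log z}
\end{equation}
uniformly for $2\le z\le M$ and all such $a_n$.  Negative $\theta$ are trivially
admissible, so the supremum $\theta^*$ of the admissible exponents lies in $[0,1]$.  It
suffices to show that $\theta^*=1$, for we may then take $z=2$.

Suppose that $\theta^*<1$.  Then we can fix $\theta\in(\theta^*,1)$ with
$2-1/\theta<\theta^*$, and $\delta>0$ so small that
$$
\Delta:=1-\theta-13\delta>0,\qquad1-\Delta/\theta<\theta^*.
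$$
We shall prove (\ref{admissible}) for this $\theta$ under the restrictions that $M$ is
large, $z\le M^\delta$ and $M/2<m\le M$.  The restriction on $z$ is harmless, since we can
replace $z$ by $\min(z,M^\delta)$.  Given $\theta'\in(\theta^*,\theta)$, we can then sum
over dyadic ranges of $m\ge M^{\theta'/\theta}$ and use (\ref{HB}) for smaller $m$.  This
makes $\theta'$ admissible, a contradiction.  We may assume that $a_n$ is supported on a
single class modulo $4$.

\step{Step I.} \textit{Passing to all integers $m$.}
We use smooth sieve weights as in \cite[Appendix D]{gt}.  Fix a real smooth $\psi$
supported on $(-1,1)$ with $\psi(0)=1$, and put
$$
\beta(m)=\Bigl(\sum_{e\mid m}\mu(e)\psi\Bigl(\frac{\log e}{\log z}\Bigr)\Bigr)^2
=\sum_{e\mid m}\lambda_e.
$$
Then $\beta(m)=1$ for $z$-rough $m$, the $\lambda_e$ are supported on square-free
$e<z^2$, and $\sum|\lambda_e|\ll z^2$.  Write
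$\psi(u)=\int\Psi(\tau)e^{-(1+i\tau)u}d\tau$ with $\Psi$ rapidly decreasing.  For
square-free $e$ we get
\begin{equation}\label{fourier}
\lambda_e=\iint\Psi(\tau)\Psi(\tau')\prod_{p\mid e}(\vartheta_p-1)\,d\tau\,d\tau',
\end{equation}
where $\vartheta_p=(1-p^{-(1+i\tau)/\log z})(1-p^{-(1+i\tau')/\log z})$ for $p<z$, and
$\vartheta_p=1$ for $p\ge z$.  By Mertens' estimates,
$\sum_{p<z}|\vartheta_p|/p\le4\log(2+|\tau|)+O(1)$.  Hence the mean value
$\sum\lambda_e/e$ of $\beta$ is $\ll1/\log z$, and
\begin{equation}\label{Pi}
\Pi:=\prod_{p\le M}\Bigl(1+\frac{|\vartheta_p|}{p-1}\Bigr)
\ll(2+|\tau|)^4\,\frac{\log M}{\log z}.
\end{equation}

Fix a smooth $W_0\ge0$ supported on $[\frac14,2]$ with $W_0\ge1$ on $[\frac12,1]$.  Put
$$
Y=M^{6\delta},\qquad W(u)=W_0(u)-\sqrt Y\,W_0(Yu),\qquad
\Sigma=\sum_{m\ge1}\beta(m)W\Bigl(\frac mM\Bigr)|A(m)|^2.
$$
Write $m=d\ell^2$ with $d$ square-free.  The terms with $d>2M/Y$ are non-negative, and
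they majorize the sum to be estimated.  For $d\le2M/Y$, expand $\beta$ and write
$A(d\ell^2)=\sum_{r\mid\ell}\mu(r)A_r(d)$, where $A_r$ is the part of $A$ with $r\mid n$.
We must then sum $W(d\ell^2/M)$ over the positive multiples $\ell$ of
$c=[r_1,r_2,e/(e,d)]$.  This sum is trivially $\ll c^{-1}\sqrt{M/d}$.  Since
$\int_0^\infty W(u^2)du=0$, it is also at most the total variation of $W$, which is
$\ll\sqrt Y$.  So it is $\ll\sqrt{w(d,r_1)w(d,r_2)}$, where
$w(d,r)=\min(\sqrt Y,r^{-1}\sqrt{M/d})$.  By (\ref{HB}) on dyadic ranges of $d$,
$$
\sumf_{d\le2M/Y}w(d,r)|A_r(d)|^2\ll_\epsilon
\frac{M^\epsilon}r\Bigl(\frac M{\sqrt Y}+N\sqrt Y\Bigr)\sum_{n:\,r\mid n}|a_n|^2.
$$
By the Cauchy--Schwarz inequality and the divisor bound, the terms with $d\le2M/Y$ thus
contribute $\ll z^2M^{2\epsilon}(M/\sqrt Y+N\sqrt Y)\ll M^{1-\delta/2}$.  It remains to
show that $\Sigma\ll M/\log z$.

\step{Step II.} \textit{The functional equation.}
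Open the square in $\Sigma$.  For a pair $n_1,n_2$ put $g=(n_1,n_2)$,
$q=n_1n_2/g^2\equiv1\pmod4$ and $\chi=(\frac\cdot q)$, an even primitive character.  Then
\begin{equation}\label{series}
\sum_m\frac{\beta(m)}{m^s}\leg m{n_1n_2}
=L(s,\chi)\prod_{p\mid g}\Bigl(1-\frac{\chi(p)}{p^s}\Bigr)
\sum_{(e,n_1n_2)=1}\frac{\lambda_e\chi(e)}{e^s}.
\end{equation}
The Mellin transform of $W$ is $\widetilde W_0(s)(1-Y^{1/2-s})$.  Apply Mellin inversion
and move to $\operatorname{Re}s=-1$.  There is a pole only when $n_1=n_2$.  The residue of
(\ref{series}) is then non-negative and at most the mean value of $\beta$, so the poles
contribute $O(M/\log z)$ in all.

Put $s=1-w$.  We have
\begin{align*}
L(1-w,\chi)&=\Bigl(\frac q\pi\Bigr)^{w-1/2}\frac{\Gamma(w/2)}{\Gamma((1-w)/2)}L(w,\chi),\\
L(w,\chi)&=\zeta(2w)\prod_{p\mid q}(1-p^{-2w})\sumf_{k\ge1}\frac{\chi(k)}{k^w}.
\end{align*}
For $p\nmid q$, multiplying the last sum by $\chi(p)p^{w-1}$ has the effect of multiplying
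its $k$-th term by $b_p:=(p,k)^{2w}/p$, as one checks on the Euler factor at $p$.  So the
rest of $\Sigma$ is
\begin{multline}\label{dual}
\frac1{2\pi i}\int_{(2)}\Phi(w)M^{1-w}\sumf_{k\ge1}k^{-w}\sum_{n_1,n_2}
a_{n_1}\overline{a_{n_2}}\leg kq\prod_{p\mid q}\frac{p^w-p^{-w}}{\sqrt p}\\
\times\prod_{p\mid g}(1-b_p)\sum_{(e,n_1n_2)=1}\lambda_e\prod_{p\mid e}b_p\;dw,
\end{multline}
where
$$
\Phi(w)=\widetilde W_0(1-w)(1-Y^{w-1/2})\,\zeta(2w)\,
\pi^{1/2-w}\frac{\Gamma(w/2)}{\Gamma((1-w)/2)}.
$$
The pole of $\zeta(2w)$ is cancelled, so $\Phi$ is holomorphic for
$\operatorname{Re}w>0$.  We have $\Phi(w)\ll|w|^{-1}(1+|w|)^{-2}$ for
$0<\operatorname{Re}w\le\frac14$, and $\Phi(w)\ll_\sigma Y^\sigma|w|^{-2}$ on
$\operatorname{Re}w=\sigma\ge2$.

\step{Step III.} \textit{Choosing where the small primes end.}
In (\ref{dual}), expand
$$
\prod_{p\mid q}(p^w-p^{-w})=\sum_{\substack{v_1x_1=n_1/g\\v_2x_2=n_2/g}}
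\mu(x_1x_2)\Bigl(\frac{v_1v_2}{x_1x_2}\Bigr)^w,
\qquad
\prod_{p\mid(g,k)}(1-b_p)=\sum_{f\mid(g,k)}\mu(f)f^{2w-1}.
$$
By a \textit{term} we mean the integral belonging to a tuple $(n_1,n_2,k,v_1,v_2,f)$.
Moving to $\operatorname{Re}w=\sigma$, we bound a term by
$O_\sigma(M^2(Yz^4f^2v_1v_2/kM)^\sigma)$.  Note that $fv_i\le N$.  If
\begin{equation}\label{discard}
\min(fv_1,fv_2)\le kM^{\Delta+2\delta},
\end{equation}
then $Yz^4f^2v_1v_2/kM\le\min(M^{-\delta},M/k)$.  Taking $\sigma$ large, we see that any
collection of terms satisfying (\ref{discard}) contributes $O(1)$.  This disposes of
$k>M$.  Split the other $k$ into $O(1)$ ranges $KM^{-\delta}<k\le K$ with $1\le K\le M$,
and fix one of them.

Let $y_j=M^{2^{-j}}$ for $j=1,2,\ldots$, stopping at the first $j$ with $y_j\le2$.  For
$i=1,2$ consider the condition
$$
C_i(j):\qquad\text{the $y_j$-rough part of $fv_i$ is at least $KM^{\Delta+\delta-\delta/j}$.}
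$$
The \textit{level} of a term is the least $j$ for which both $C_1(j)$ and $C_2(j)$ hold.
Terms with no level satisfy (\ref{discard}), and we discard them.  Divide the terms of
level $j$ into at most $4^j$ classes, according to which of the $C_i(j')$ with $j'\le j$
hold.  Fix a class, put $y=y_j$, and let `rough' mean $y$-rough.  Membership in the class
amounts to two conditions, the $i$-th of which involves only the rough part of $fv_i$.

If $j\ge2$, there is an $i$, depending only on the class, for which $C_i(j-1)$ fails.  The
primes of $fv_i$ in $[y_j,y_{j-1})$ then have product greater than $M^{\delta/j^2}$.  So,
for this $i$,
\begin{equation}\label{gain}
\text{the rough part of $fv_i$ has at least $\delta2^{j-1}/j^2$ prime factors.}
\end{equation}

\step{Step IV.} \textit{The small primes.}
Move the terms of our class to $w=1/\log M+it$.  Insert (\ref{fourier}), and fix $\tau$
and $\tau'$.  The class imposes no condition at the primes $p<y$, so at these primes we
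can undo the expansions of Step III and carry out the sum over $e$.  From now on
$e,f,g,v_i,x_i$ denote the rough parts of these variables.  Thus $n_i=u_igv_ix_i$, with
$u_i$ composed of primes $p<y$.  These primes contribute the $(u_1,u_2)$ entry of the matrix
$$
\mathbf T=\bigotimes_{p<y}
\begin{pmatrix}1-b_p+\vartheta_pb_p&c_p\\c_p&1-b_p\end{pmatrix},
\qquad c_p=\leg kp\frac{p^w-p^{-w}}{\sqrt p},
$$
where the rows and columns at $p$ are indexed by the exponents of $p$ in $u_1$ and $u_2$.
(At $p=2$ use the Kronecker symbol; only the first entry occurs.)

Suppose for a moment that $w=it$, and omit the summand $\vartheta_pb_p$.  If $p\mid k$, the
matrix at $p$ is the scalar $1-p^{-1+2it}$.  If $p\nmid k$, it is normal, with eigenvalues
$1-p^{-1}\pm2ip^{-1/2}\sin(t\log p)$.  In both cases its operator norm is exactly
$|1-p^{-1+2it}|$.  Therefore, on $w=it$,
$$
\|\mathbf T\|\le\Pi\prod_{p<y}|1-p^{-1+2it}|
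\asymp\frac\Pi{|\zeta(1+1/\log y-2it)|}\ll\Pi\,\Bigl|w+\frac1{\log y}\Bigr|.
$$
Restrict $\mathbf T$ to $u_1,u_2\le N$.  Its entries are then finite combinations of powers
$r^w$ with $0<r\le N^2k^2\le M^4$.  So $M^{-4w}\mathbf T/(w+1/\log y)$ is bounded and
holomorphic in $\operatorname{Re}w\ge0$.  By the Phragm\'en--Lindel\"of principle our bound
for $\|\mathbf T\|$ persists on $w=1/\log M+it$.  As $1/\log y=2^j/\log M$, on that line
\begin{equation}\label{norm}
|\Phi(w)|\,\|\mathbf T\|\ll2^j\Pi/(1+t^2).
\end{equation}

Detect the condition $(v_1x_1,v_2x_2)=1$ by M\"obius inversion, with variable $r$.  For our
fixed $\tau,\tau'$, the class contributes
$$
\frac1{2\pi i}\int\Phi(w)M^{1-w}\sumf_k\sum_{e,g}\sum_{f\mid(g,k)}\gamma\,
\sum_r\mu(r)\sum_{u_1,u_2}\mathbf T(u_1,u_2)\,\Xi_1(u_1)\,\Xi_2(u_2)\,dw.
$$
Here $e$ is a square-free product of primes in $[y,z)$,
$$
\gamma=k^{-w}\mu(f)f^{2w-1}\prod_{p\mid g,\ p\nmid k}\Bigl(1-\frac1p\Bigr)
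\prod_{p\mid e}(\vartheta_p-1)b_p\ll\frac{5^{\omega(e)}}{ef},
$$
and
$$
\Xi_1(u)=\sum_{v,x}\frac{a_{ugvx}\,\mu(x)}{\sqrt{vx}}\Bigl(\frac vx\Bigr)^w\leg k{vx}.
$$
The last sum is over rough $v,x$ such that $r\mid vx$, $(e,gvx)=1$, and $fv$ satisfies the
first condition of the class.  We define $\Xi_2$ likewise, with $\overline a$ and the
second condition.  In both sums $fv\ge KM^\Delta$.  Since
$\sum_{y\le p\le M}1/p\ll j$, (\ref{norm}) and the Cauchy--Schwarz inequality bound the
contribution by
\begin{equation}\label{cauchy}
\exp(O(j))\,M\,\Pi\,\max_e\sqrt{I_1I_2},\qquad
I_i=\sum_{u,g,r}\sum_{f\mid g}\frac1f\sumf_{\substack{k\le K\\f\mid k}}
\int\frac{|\Xi_i(u)|^2}{1+t^2}\,dt.
\end{equation}

\step{Step V.} \textit{The large primes.}
If $\theta^*=0$, then $\Delta>\theta$ and the sums $\Xi_i$ are empty.  Otherwise fix
$\max(0,1-\Delta/\theta)<\theta_1<\theta_2<\theta^*$, and an integer $s$ with
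$\theta_1\le\theta_2(1-1/s)$.  Let $\kappa=j^3$ and $\mathcal E=\exp(O(j\kappa^s))$.  We
claim that for $V\le2N$, $1\le K'\le VM^{-\Delta}$ and any complex $\xi_k$,
\begin{equation}\label{induct}
\sums_{\substack{v\le V\\v\text{ rough}}}\kappa^{\omega(v)}
\Bigl|\sumf_{1\le k\le K'}\xi_k\leg kv\Bigr|^2
\ll\frac{\mathcal EV}{\log M}\sum_k|\xi_k|^2.
\end{equation}
As in \cite{landreau}, we control the weight by a small divisor.  Let $d$ be the product
of the $\lfloor\omega(v)/s\rfloor$ least prime factors of $v$.  Then $d\le V^{1/s}$ and
$\kappa^{\omega(v)}\le\kappa^{s+s\omega(d)}$.  Since $M$ is large,
$K'\le V^{\theta_1}\le(V/d)^{\theta_2}$.  Fix $d$, the class of $v/d$ modulo $8$ and the
parity of $k$.  By quadratic reciprocity and the admissibility of $\theta_2$, used with
sieve parameter $\min(\max(y,2),V/d)$, the unweighted sum over $v/d$ is
$\ll2^jV(d\log M)^{-1}\sum|\xi_k|^2$.  Finally $\sum\kappa^{s\omega(d)}/d\le\mathcal E$,
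the sum being over rough square-free $d\le M$.  This proves (\ref{induct}).

Now let $\alpha_v$ be supported on odd square-free rough $v\in[K'M^\Delta,N]$.  By
Plancherel's theorem (Gallagher's lemma \cite{gallagher}),
$$
\int_{t_0}^{t_0+1}\Bigl|\sum_v\frac{\alpha_vv^{it}}{\sqrt v}\leg kv\Bigr|^2dt
\ll\int_0^\infty\Bigl|\sum_{V/2<v\le V}\frac{\alpha_vv^{it_0}}{\sqrt v}\leg kv\Bigr|^2
\frac{dV}V.
$$
Sum over $k$, apply the dual of (\ref{induct}) for each $V$, and sum over $t_0\in\Z$.  We get
$$
\sumf_{k\le K'}\int\Bigl|\sum_v\frac{\alpha_vv^{it}}{\sqrt v}\leg kv\Bigr|^2
\frac{dt}{1+t^2}\ll\frac{\mathcal E}{\log M}\sum_v\kappa^{-\omega(v)}|\alpha_v|^2.
$$
In $\Xi_i$, apply the Cauchy--Schwarz inequality to the sum over $x$, using
$\sum_x\kappa^{\omega(x)}/x\le\mathcal E$.  Then apply the last display to the variable
$k/f$, with $K'=K/f$.  There are $2^{\omega(vx)}$ choices of $r$, so
$$
I_i\ll\frac{\mathcal E}{\log M}\sum_n|a_n|^2\sum_{g,v,x,f}
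\frac1f\Bigl(\frac2\kappa\Bigr)^{\omega(vx)}.
$$
In the inner sum $gvx$ is the rough part of $n$, $f\mid g$, and $fv$ satisfies the $i$-th
condition of the class.  The rough part of $n$ has at most $2^j$ prime factors.  So even
with an additional weight $2^{\omega(fv)}$, the inner sum is at most
$$
\prod_{p\mid n,\ p\ge y}\Bigl(1+\frac2p+\frac6\kappa\Bigr)
\le\exp\bigl(O(j)+6\cdot2^j/j^3\bigr).
$$
If $j\ge2$, then by (\ref{gain}) this weight is at least $2^{\delta2^{j-1}/j^2}$ for one
value of $i$.  Insert these bounds in (\ref{cauchy}), integrate over $\tau,\tau'$ using
(\ref{Pi}), and sum over all classes.  We conclude that (\ref{dual}) is
$$
\ll\frac M{\log z}\sum_{j\ge1}
\exp\Bigl(O(j^{3s+1})+\frac{6\cdot2^j}{j^3}-\frac{\delta\log2}4\cdot\frac{2^j}{j^2}\Bigr)
\ll\frac M{\log z}.
$$
Thus $\Sigma\ll M/\log z$.  This proves Proposition \ref{prop:sieve}, and with it the Main
Theorem.\qed

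\end{document}
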